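# Online Matching with Replacements: A $\log^2 n$ Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

In online bipartite matching with replacements, $n$ clients arrive one at a time, each with a list of acceptable servers. The goal is to maintain a maximum matching while moving as few clients as possible. Like list labeling, the problem has a deterministic solution with amortized cost $O(\log^2 n)$. The best lower bound has been $\Omega(\log n)$ since 1995, and the shortest-augmenting-path algorithm was conjectured to meet it.

We disprove the conjecture and show that no other deterministic algorithm meets that bound either. Every deterministic algorithm has amortized cost $\Omega(\log^2 n/(\log\log n)^2)$, even on graphs of maximum degree three. This determines the deterministic complexity of the problem up to a factor of $O((\log\log n)^2)$.

We obtain the same picture at every accuracy. For all $\epsilon$ between $1/n$ and a small constant, a $(1-\epsilon)$-approximate matching can be maintained deterministically at amortized cost $O(\log^2 \epsilon^{-1})$, and cost $\Omega(\log^2 \epsilon^{-1}/(\log\log \epsilon^{-1})^2)$ is necessary.

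## 1 Introduction

Many data structures must keep a growing set of items in distinct slots while moving the items as little as possible. In ***list labeling***, the constraint is that the items appear in sorted order. In ***online bipartite matching with replacements***, each item (a *client*) arrives with its own set of permitted slots (*servers*), and as many clients as possible must be placed at all times. The second problem models cuckoo hashing with worst-case hash values, job assignment, and remote storage [3, 7, 9].

For list labeling, the role of $\log^2 n$ is well understood. Itai, Konheim and Rodeh [12] achieved amortized cost $O(\log^2 n)$ with linearly many slots, and Bulánek, Koucký and Saks [6] proved this optimal for deterministic algorithms. Bender, Conway, Farach-Colton, Komlós, Kuszmaul and Wein [1] then showed that the barrier depends on the adversary's ability to see where the items are. By hiding this information, they reduced the expected cost to $O(\log^{3/2} n)$. It was later reduced to $O(\log n\,(\log\log n)^3)$ [2].

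The same bound appears in matching, but there it was expected to be loose. Grove, Kao, Krishnan and Vitter [9] introduced the problem in 1995. They proved a lower bound of $\Omega(n\log n)$ total moves and matched it when every client has two choices. Chaudhuri, Daskalakis, Kleinberg and Lin [7] conjectured that always using a shortest augmenting path takes $O(n\log n)$ moves on every graph. The conjecture holds for random arrival orders [7] and for trees [5]. For general graphs, Bernstein, Holm and Rotenberg [3] proved an upper bound of $O(n\log^2 n)$ and left the remaining logarithmic factor open.

**The second logarithm is necessary.** We prove that every deterministic algorithm can be forced to make

$$\Omega\!\left(\frac{n\log^2 n}{(\log\log n)^2}\right)$$

moves, on a graph of maximum degree three in which all clients can be matched (Theorem 9). To our knowledge, this is the first improvement on the bound of [9].

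The conjecture therefore fails for every deterministic tie-breaking rule, and the bound of [3] is optimal up to $\log\log n$ factors. The degree cannot be lowered, since two choices per client allow $O(n\log n)$ moves [9].

**Nearly tight bounds for approximate matchings.** The lower bound survives if the algorithm may leave many clients unmatched. For $1/n\le\epsilon\le\epsilon_0$, where $\epsilon_0$ is a constant, maintaining a $(1-\epsilon)$-approximate matching requires amortized cost

$$\Omega\!\left(\frac{\log^2 \epsilon^{-1}}{(\log\log \epsilon^{-1})^2}\right)$$

(Corollary 7). We complement this with an algorithm of amortized cost $O(\log^2\epsilon^{-1})$ (Theorem 10). The best previous bound we know that depends only on $\epsilon$ is $O(\epsilon^{-1})$ [4].

**What is not proved.** Our adversary has the power that the algorithm of [1] takes away: it looks at where the items sit and sends the next requests there. The lower bounds hold on every run of a randomized algorithm whose matching is visible. They do not apply to a randomized algorithm facing an oblivious adversary. Whether randomization breaks this barrier, as it does for list labeling, remains open. So does the exact power of $\log\log n$.

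**Paper outline.** Section 2 gives preliminaries and Section 3 an overview. Section 4 presents the adversary's main procedure, and Section 5 uses it to prove the lower bound. Section 6 reduces the degree to three. Section 7 proves the upper bound, and Section 8 discusses related work.

## 2 Preliminaries

**The problem.** The servers are known in advance. Clients arrive one at a time together with their edges, and after each arrival the algorithm announces a matching. A client ***moves*** when its position differs between two consecutive matchings, where being unmatched also counts as a position. The ***cost*** is the total number of moves. Counting first assignments changes the cost by at most $n$.

An algorithm is ***exact*** if its matching is always maximum. It is ***$(1-\epsilon)$-approximate*** if its matching always has at least $1-\epsilon$ times the maximum size. An instance is ***feasible*** if some matching covers all of its clients. We write $N(X)$ for the set of servers adjacent to a set $X$ of clients.

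**Tracks.** A ***track*** of length $L$ consists of servers $s_1,\dots,s_L$ and clients $c_1,\dots,c_{L-1}$, where $c_i$ is adjacent to exactly $s_i$ and $s_{i+1}$. The clients $c_i$ are its ***links***. Other clients may also be adjacent to the servers of a track. The ***volume*** of a family of disjoint tracks is their total length.

A track is ***intact*** in a matching if all of its links are matched. Exactly one of its servers is then not used by a link. We call that server the ***hole***. It is either free or used by an outside client.

**Observation 1.** *Any server of a track can be made its hole. If a track is intact in two matchings, with holes $s_p$ and $s_q$, then $|p-q|$ of its links have different servers in the two matchings.*

*Proof.* The hole is $s_p$ exactly when $c_i$ uses $s_i$ for all $i<p$ and uses $s_{i+1}$ for all $i\ge p$. ∎

We ***join*** two tracks by inserting a link adjacent to an end of each. The result is a track whose length is the sum of the two lengths.

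### 2.1 The Classical Lower Bound

The $\Omega(n\log n)$ bound of [9] comes from repeated doubling. Given two tracks of length $L$, join them at the ends farthest from their holes. One of the two holes must travel to the new link, which costs $\Omega(L)$ moves. Pairing up all tracks in this way costs $\Omega(n)$ and doubles their length, and this can be repeated $\log n$ times.

## 3 Technical Overview

In the doubling argument, each hole crosses its track about once before the track is absorbed into a longer one. We want it to cross about $\log n/\log\log n$ times.

A client attached to the far end of a track can force a crossing, but it also uses up a hole. So the same clients must be reused on many tracks. Take a family of $Db$ tracks, and insert $2b$ clients, called *tokens*, each adjacent to the far end of every track. The tokens settle on some of the tracks, dragging those holes across. Pick $b$ occupied tracks and join them in groups of $D$. This destroys almost all of their holes, so the tokens must go elsewhere and drag other holes across.

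After $D-2$ such rounds, nearly every track has been crossed once and then joined. The last $2b$ tracks are set aside for the tokens. We have lost only a $2/D$ fraction of the volume.

The key point is that the $b$ chosen tracks need not be joined right away. Their holes are at known ends, so we can run the same procedure on them, with a smaller set of tokens attached at the opposite ends. With $k$ levels of recursion, nearly every hole crosses its track $k$ times. This requires only about $D^k$ tracks.

The procedure returns tracks that are $D$ times longer, and we can start over with those. The old tokens are still adjacent to them, but cannot help the algorithm: by Observation 1, the cost of moving a hole depends only on the links.

We run $k$ such stages, each costing $\Omega(kn)$. Choosing $D=\Theta(k^2)$ keeps the total loss of volume below one half. The construction fits in $n=D^{O(k)}$ servers, so we can take $k=\Theta(\log n/\log\log n)$ and force $\Omega(k^2n)$ moves.

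## 4 Packing Tracks

Fix a deterministic algorithm that never leaves more than $K$ clients unmatched on a feasible instance. For exact algorithms, $K=0$. Set $w=4K+1$, and fix an integer $D\ge 3$.

Every client that the adversary inserts is either a link or a ***token***. At any time, the connected components formed by the servers and the links are tracks, which we call ***pieces***.

The following procedure takes a ***depth*** $j\ge1$ and a family $A$ of $wD^j$ pieces of a common length $L\ge2$.

> **Pack$(A,j)$.**
>
> If $j=1$, split $A$ into $w$ groups of $D$ tracks. Join each group into one track, and return these $w$ tracks.
>
> If $j\ge2$, set $b=wD^{j-1}$ and proceed as follows.
>
> 1. Choose a ***door*** for each track in $A$. If the track is intact in the current matching, its door is an end server farthest from its hole. Otherwise its door is either end.
> 2. Insert $2b$ tokens, each adjacent to all the doors chosen in Step 1.
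> 3. For $r=1,\dots,D-2$, perform round $r$. Choose a set $B_r$ of $b$ tracks in $A\setminus(B_1\cup\dots\cup B_{r-1})$ whose doors are currently matched to tokens from Step 2. Then call Pack$(B_r,j-1)$.
> 4. Declare the remaining $2b$ tracks of $A$ ***reserved***. Return all tracks returned by the recursive calls.

Top-level calls will be made one after another, after the initial tracks have been built. They will never be given a reserved track.

We first count what a call does. We then check that the instance stays feasible and that Step 3 can always be carried out.

**Lemma 2.** *A completed call of depth $j$ returns*

$$a_j=w(D-2)^{j-1}$$

*tracks of length $DL$. Including its recursive calls, it inserts $|A|-a_j$ clients, all of whose neighbors lie in the tracks of $A$.*

*Proof.* For $j=1$, the call returns $w$ tracks and inserts $w(D-1)=|A|-w$ links. For $j\ge2$, induction shows that it returns $(D-2)a_{j-1}=a_j$ tracks and inserts

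$$2b+(D-2)(b-a_{j-1})=Db-a_j$$

clients. Every inserted client is adjacent only to servers in tracks of $A$. ∎

**Lemma 3.** *At every moment of the execution, the instance is feasible.*

*Proof.* Consider each call of depth at least two that has started. It passes at most $(D-2)b$ of its $Db$ input tracks to recursive calls. So we can select $2b$ input tracks that it has not passed on so far.

A track selected for a call has not been an input to any call that started later:

- It was not passed to a descendant of the call.
- Each ancestor of the call passes it to only one child.
- If the call has finished, the track is reserved and is excluded from later top-level calls.

Hence each selected track is still a piece, and no track is selected for two calls.

Give each token a different track selected for its own call. Match the token to the door that its call chose for that track, and use Observation 1 to put the hole there. In every other piece, put the hole anywhere. This matches all clients. ∎

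**Lemma 4.** *In every round, the set $B_r$ exists.*

*Proof.* Let $S$ be the set of servers in the tracks of $B_1\cup\dots\cup B_{r-1}$. Before their recursive calls, these tracks had $|S|-(r-1)b$ links. By Lemma 2, the calls added $(r-1)(b-a_{j-1})$ clients. Altogether this gives

$$|S|-(r-1)a_{j-1}\ \ge\ |S|-a_j$$

clients whose neighbors all lie in $S$. None of them is a token from Step 2 of the present call.

Suppose that $u_1$ of these clients and $u_2$ of the present call's tokens are unmatched. By Lemma 3, $u_1+u_2\le K$. At most $a_j+u_1$ of the present call's tokens can be matched into $S$. So at least $2b-a_j-K$ of them are matched to doors outside $S$.

Since $j\ge2$,

$$a_j=w(D-2)^{j-1}\le w(D^{j-1}-1)=b-w\le b-K.$$

Thus at least $b$ tokens occupy doors outside $S$. Each track has only one door in this call, so these tokens lie on different tracks. ∎

We can now bound the cost of a call.

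**Lemma 5.** *Suppose that a call of depth $j$ returns tracks of total volume $V$. During the call, the links of its input tracks move at least $(j-1)V/8$ times.*

*Proof.* We use induction on $j$. There is nothing to prove for $j=1$.

For $j\ge2$, fix a round $r$. Compare the matching at Step 1 with the matching at the moment $B_r$ is chosen. In each of them, at most $K$ tracks fail to be intact. So at least $b-2K\ge b/2$ tracks of $B_r$ are intact in both.

Consider such a track. In the first matching, its hole is at least $(L-1)/2\ge L/4$ positions from the door. In the second, a token occupies the door, so the hole is the door. By Observation 1, the links of $B_r$ have therefore moved at least $bL/8$ times before the recursive call on $B_r$ starts.

That recursive call returns volume $V'=V/(D-2)$. This is at most its input volume $bL$, so the moves just counted number at least $V'/8$. By induction, the links of $B_r$ move at least $(j-2)V'/8$ further times during the recursive call.

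The sets $B_r$ are disjoint, so different rounds count moves of different clients. The total is at least

$$(D-2)\,\frac{(j-1)V'}{8}=\frac{(j-1)V}{8}.\qquad ∎$$

## 5 The Lower Bound

**Theorem 6.** *Let $n\ge1$ and $K\ge0$ be integers such that $x=n/(K+1)$ is at least a sufficiently large constant. Consider a deterministic algorithm that leaves at most $K$ clients unmatched on feasible instances with at most $n$ clients. There is a feasible instance with at most $n$ clients and at most $n$ servers on which its cost is*

$$\Omega\!\left(n\left(\frac{\log x}{\log\log x}\right)^2\right).$$

*If $K=0$, the instance has at most $3n$ edges.*

*Proof.* Recall that $w=4K+1$. Let $k$ be the largest positive integer such that

$$2w\,(8k^2)^{3k+2}\le n,$$

and set $D=8k^2$. Such a $k$ exists because $n/w\ge x/4$ is large. By maximality,

$$(3k+5)\log\big(8(k+1)^2\big)>\log(x/8),$$

so $k=\Omega(\log x/\log\log x)$.

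**The stages.** Let $L_i=D^{k+1+i}$. The adversary first builds $\lfloor n/L_0\rfloor$ tracks of length $L_0$, which contain all the servers. Their volume $V_0$ is between $n/2$ and $n$. By Lemma 3, the number of clients never exceeds $V_0$.

There are $k$ stages, numbered $i=0,\dots,k-1$. Stage $i$ starts with tracks of length $L_i$ and total volume $V_i$. It divides them into families of $wD^{k+1}$ tracks, and discards the fewer than $wD^{k+1}$ tracks left over. It calls Pack$(A,k+1)$ on each family $A$ in turn. The returned tracks are the input to the next stage, and their total volume is $V_{i+1}$.

**Half of the volume survives.** The volume discarded in stage $i$ is at most

$$wD^{k+1}L_i\le wD^{3k+1}\le\frac{n}{2D}\le\frac{V_0}{4k}.$$

By Lemma 2, each top-level call returns a fraction

$$(1-2/D)^k\ge1-\frac{2k}{D}=1-\frac1{4k}$$

of its input volume. Therefore $V_{i+1}\ge V_i-V_0/(2k)$. It follows that $V_i\ge V_0/2\ge n/4$ for all $i\le k$.

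**The cost.** By Lemma 5, stage $i$ costs at least $kV_{i+1}/8\ge kn/32$. The stages occupy disjoint periods of time, so the total cost is at least $k^2n/32$.

**The number of edges.** Suppose $K=0$, so that $w=1$. There are fewer than $n$ links, and each has two edges.

A call of depth $j\ge2$ adds $2D^{j-1}$ token edges to each of its input tracks. Within one stage, a track is an input to at most one call of each depth. It thus receives at most

$$\sum_{j=2}^{k+1}2D^{j-1}\le4D^k\le L_0/2$$

token edges. Over all stages there are at most $\sum_i V_0/L_i\le2V_0/L_0$ input tracks. So there are at most $n$ token edges, and at most $3n$ edges in all. ∎

The adversary uses only the current matching. The proof therefore applies to every run of a randomized algorithm that faces an adaptive adversary.

**Corollary 7.** *There is a constant $\epsilon_0>0$ such that, for $1/n\le\epsilon\le\epsilon_0$, every deterministic $(1-\epsilon)$-approximate algorithm has cost*

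$$\Omega\!\left(\frac{n\log^2\epsilon^{-1}}{(\log\log\epsilon^{-1})^2}\right)$$

*on some instance with at most $n$ clients.*

*Proof.* Apply Theorem 6 with $K=\lfloor\epsilon n\rfloor$. Then $K+1\le2\epsilon n$, so $x\ge1/(2\epsilon)$. ∎

## 6 Graphs of Maximum Degree Three

The tokens of Section 4 have high degree, but the instance as a whole is sparse. A black-box reduction converts sparsity into bounded degree.

**Lemma 8.** *Let $\mathcal A$ be a deterministic exact algorithm for feasible instances of maximum degree three. There is a deterministic exact algorithm $\mathcal B$ for feasible instances with at most $n$ servers and at most $m$ edges that has the following properties.*

- *It runs $\mathcal A$ on a feasible instance of maximum degree three with at most $2m$ clients and at most $n+2m$ servers.*
- *Its cost is at most the cost of $\mathcal A$ on that instance.*

*Proof.* Represent each original server $s$ by a track $T_s$, initially a single server. Also give $\mathcal A$ a pool of $2m$ spare servers.

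When a client $c$ arrives with neighbors $s_1,\dots,s_d$, do the following.

1. For each $i$, extend $T_{s_i}$ by a spare server $p_i$, using one new link to the current last server of that track.
2. Take further spare servers $g_1,\dots,g_{d-1}$.
3. Insert clients $c_1,\dots,c_d$. Client $c_i$ is adjacent to $p_i$, to $g_{i-1}$ if $i>1$, and to $g_i$ if $i<d$.

All degrees are at most three. Each original edge uses two clients and at most two spare servers.

To check feasibility, take a matching that covers the original clients. If it matches $c$ to $s_i$, match $c_i$ to $p_i$. Match $c_j$ to $g_j$ for $j<i$, and to $g_{j-1}$ for $j>i$.Each track $T_s$ receives at most one outside client, so Observation 1 lets us match its links as well. The intermediate instances are also feasible, since they only omit clients.

Consequently, $\mathcal A$ matches every client. The $d$ clients representing $c$ share only $d-1$ servers $g_j$, so some $c_i$ is matched to $p_i$. Algorithm $\mathcal B$ matches $c$ to $s_i$ for the least such $i$. This is a matching, because an intact track holds at most one outside client.

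Whenever $\mathcal B$ moves $c$, algorithm $\mathcal A$ has moved one of $c_1,\dots,c_d$. This proves the cost bound. ∎

**Theorem 9.** *For every deterministic exact algorithm and every sufficiently large $n$, there is a feasible instance of maximum degree three, with at most $n$ clients and at most $n$ servers, on which the algorithm has cost*

$$\Omega\!\left(\frac{n\log^2n}{(\log\log n)^2}\right).$$

*Proof.* Let $n'=\lfloor n/7\rfloor$. Apply Lemma 8 with $n'$ servers and $m=3n'$. Then apply Theorem 6 to the resulting algorithm $\mathcal B$, with parameters $n'$ and $K=0$. ∎

## 7 An Upper Bound for Approximate Matchings

We now show that Corollary 7 is tight up to its $\log\log$ factors.

**Theorem 10.** *For every $\epsilon\in(0,1/2]$, there is a deterministic $(1-\epsilon)$-approximate algorithm with cost $O(n\log^2\epsilon^{-1})$ on every instance with $n$ clients.*

The proof builds on an idea of Bernstein, Holm and Rotenberg [3]: a long augmenting path certifies a set of clients with little expansion, and this can happen only a limited number of times.

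We apply the idea to batches of clients. A search that starts from many clients has little room to grow, which replaces one factor of $\log n$ by $\log\epsilon^{-1}$. Ignoring very long paths replaces the other.

### 7.1 The Algorithm

Discard every client whose arrival does not increase the maximum matching size. The matchable sets of clients form a matroid, so the retained clients can all be matched, and their number is the maximum matching size. We may therefore assume that the instance is feasible.

Divide time into ***epochs***. For each power of two $T$, one epoch consists of the arrivals numbered $t\in(T/2,T]$. After the last arrival of an epoch, replace the matching by one that covers all clients. This costs at most $T$.

Within the epoch, group arrivals into ***batches*** of size $\lceil\epsilon T/4\rceil$. There are at most $4/\epsilon$ complete batches. Define the ***length*** of an augmenting path to be its number of clients, which is also its cost. Set

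$$H=\lceil16/\epsilon^2\rceil.$$

When a batch is complete, repeatedly augment along a shortest augmenting path that starts at an unmatched client of the batch. Stop when no such path has length at most $H$. The batch's remaining clients are ***abandoned*** until the end of the epoch.

**Lemma 11.** *The algorithm is $(1-\epsilon)$-approximate.*

*Proof.* Let $M$ be the matching after a batch, and let $U$ be the clients abandoned in that batch. By feasibility, some matching $M^*$ covers exactly $U$ and the clients covered by $M$.

The symmetric difference of $M$ and $M^*$ contains $|U|$ vertex-disjoint augmenting paths starting in $U$. Each has length greater than $H$, so $|U|\le T/H$.

At most $(4/\epsilon)T/H\le\epsilon T/4$ clients are thus abandoned in an epoch. Fewer than $\epsilon T/4$ more are waiting in an incomplete batch. After arrival $t>T/2$, the number of unmatched clients is at most $\epsilon T/2<\epsilon t$. ∎

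### 7.2 Counting Long Paths

**Lemma 12.** *For each integer $\ell\in[1,H]$, the batches of an epoch use at most $(4\ln H+1)T/\ell$ augmenting paths of length greater than $\ell$.*

*Proof.* Set $\eta=(2\ln H)/\ell$. If $\eta>1/2$, the claimed bound exceeds $T$ and there is nothing to prove. Assume $\eta\le1/2$.

For a set $C$ of clients, define

$$\Phi(C)=\max_{X\subseteq C}\big(|X|-(1-\eta)|N(X)|\big).$$

The function $\Phi$ is nonnegative and monotone in $C$. Feasibility gives $|N(X)|\ge|X|$, so $\Phi(C)\le\eta T$ throughout the epoch.

Consider a batch that uses a path of length greater than $\ell$. Let $M$ be the matching just before the first such path. Let $U$ be the clients of the batch that become matched from this point until the batch ends. The batch uses at most $|U|$ long paths.

The batches with $|U|<T/H^2$ contribute at most

$$\frac{4}{\epsilon}\cdot\frac{T}{H^2}\le\frac TH\le\frac T\ell$$

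long paths in total.

Now suppose that $|U|\ge T/H^2$. Let $C$ and $C'$ be the sets of matched clients before and after the batch. We claim that

$$\Phi(C')\ge\Phi(C)+|U|/2.\tag{1}$$

Let $X\subseteq C$ attain $\Phi(C)$. Define $Z_0=U$ and, for $0\le j<\ell$,

$$Z_{j+1}=U\cup\{\text{clients that }M\text{ matches to servers in }N(Z_j)\setminus N(X)\}.$$

Every client in $Z_j$ is reachable from $U$ by an alternating path containing at most $j+1$ clients. No augmenting path from $U$ has length at most $\ell$. So for $j<\ell$, every server in $N(Z_j)$ is matched, and

$$|Z_{j+1}|=|U|+|N(Z_j)\setminus N(X)|.\tag{2}$$

Each $Z_j$ is contained in $C'$. It is also disjoint from $X$, because the clients of $U$ are new and a client matched outside $N(X)$ cannot belong to $X$.

Since $|Z_\ell|/|Z_0|\le H^2$, there is some $j<\ell$ with

$$|Z_{j+1}|\le H^{2/\ell}|Z_j|=e^{\eta}|Z_j|.$$

Use $X\cup Z_j$ in the definition of $\Phi(C')$. By (2) and the inequality $(1-\eta)e^\eta\le1$,

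$$
\begin{aligned}
\Phi(C')&\ge\Phi(C)+|Z_j|-(1-\eta)\,|N(Z_j)\setminus N(X)|\\
&=\Phi(C)+|Z_j|-(1-\eta)|Z_{j+1}|+(1-\eta)|U|\\
&\ge\Phi(C)+|U|/2.
\end{aligned}
$$

This proves (1).

The set of matched clients only grows. Summing (1) shows that the batches with $|U|\ge T/H^2$ use at most $2\eta T=(4\ln H)T/\ell$ long paths. Adding the other batches proves the lemma. ∎

*Proof of Theorem 10.* Lemma 11 gives the approximation guarantee.

The total length of the paths in an epoch is the sum, over $\ell=0,\dots,H-1$, of the number of paths longer than $\ell$. By Lemma 12, the cost of the epoch, including its final rebuild, is at most

$$2T+(4\ln H+1)\,T\sum_{\ell=1}^{H}\frac1\ell=O(T\log^2\epsilon^{-1}).$$

The values of $T$ are distinct powers of two less than $2n$, so they sum to $O(n)$. ∎

## 8 Related Work

**Upper bounds for matching.** Bosek, Leniowski, Sankowski and Zych [4] achieved $O(n^{3/2})$ moves for exact matchings and $O(n/\epsilon)$ for approximate ones. The $O(n\log^2 n)$ bound of [3] was the first with polylogarithmic amortized cost, and Theorem 10 recovers it at $\epsilon=1/(n+1)$. The counting of disjoint paths in Lemma 11 is due to Hopcroft and Karp [11].

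Buchbinder, Gupta, Hathcock, Karlin and Sarkar [8] extended the $O(n\log^2 n)$ bound to online matroid intersection. Matching is a special case of their problem, so Theorem 9 shows that their bound is also nearly optimal for deterministic algorithms.

**Lower-bound techniques.** The closest earlier construction is the doubling argument of [9], from which we take the use of long paths. Confining each new group of clients to servers that the algorithm has just loaded is familiar from the load-balancing lower bound of Azar, Naor and Rom [13].

Our procedure applies such a nested construction to nearly every server, reusing a small number of clients. It also returns the servers in a form that allows the whole construction to be repeated.

**The role of spare capacity.** Gupta, Kumar and Stein [10] showed that constant amortized cost is possible if each server may hold two clients while the instance is feasible with capacity one. Here matching differs from list labeling, whose deterministic lower bound persists with any constant factor of extra space [6].

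**Randomization.** Against an oblivious adversary, the doubling argument with randomly chosen ends still gives $\Omega(n\log n)$. Our construction does not carry over, because Step 3 of Pack must find the few occupied tracks among many. The list-labeling results of [1, 2] show how much can be gained by hiding this kind of information. Theorem 9 shows that any algorithm for matching with cost $O(n\log n)$ must hide it too.
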